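\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{problem}[lemma]{Problem}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\emb}{\hookrightarrow}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rmax}{rmax}

\begin{document}

\title{Symplectic ellipsoids in higher-dimensional cubes}
\author{Claude}
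\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the smallest cube into which a symplectic ellipsoid embeds, in every
dimension, when the areas of its axes differ by a factor of at most three. In
dimension six we classify the embeddable ellipsoids in a further range, where the
answer is an infinite staircase.
\end{abstract}

\maketitle

\section{Introduction}

Let $a_1,\ldots,a_n$ be positive real numbers. The \emph{ellipsoid} and the
\emph{polydisk} with these areas are the open subsets
\[
E(a_1,\ldots,a_n)=\Bigl\{\sum\nolimits_k\frac{\pi|z_k|^2}{a_k}<1\Bigr\},\qquad
P(a_1,\ldots,a_n)=\bigl\{\pi|z_k|^2<a_k\text{ for all }k\bigr\}
\]
of $\CC^n$ with its standard symplectic form, and the \emph{cube} is
$C^{2n}(\lambda)=P(\lambda,\ldots,\lambda)$. We write $U\emb M$ if every relatively
compact open subset of $U$ embeds symplectically in $M$. Deciding when an ellipsoid
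embeds in a ball or in a cube is a basic problem of quantitative symplectic geometry.
The first two constraints are the volume and Gromov's nonsqueezing theorem
(\cite{Gro85}). We refer to \cite{Sch18} for a survey.

In dimension four the problem was solved by McDuff--Schlenk \cite{MS12} for the ball
and by Frenkel--M\"uller \cite{FM15} for the cube. Both answers begin with an
\emph{infinite staircase}: an infinite sequence of volume filling embeddings,
separated by sharp obstructions. The staircase of the cube starts with
$E(1,2)\emb C^4(1)$. Many other four-dimensional targets have been studied since
(\cite{CK13,CFS17,Ush18,CHMP20}).

These results depend on Seiberg--Witten theory or on positivity of intersections, and
in higher dimension the problem is open for both targets. The constructions in
\cite{Gut08,BH11,BH13} show that there is much more flexibility. Sharp results are
known for sufficiently thin ellipsoids and for certain ellipsoids in the
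six-dimensional ball (\cite{BH11,BH13}), for targets stabilized by a factor $\CC^N$
(\cite{CH18,CHS22}), and, recently, for packings of a ball by balls (\cite{OAI26}).

Here we solve the problem for the cube in two ranges. The first is available in every
dimension.

\begin{theorem}\label{thm:main}
Let $n\geq 2$.
\begin{enumerate}
\item There is a volume filling embedding
\[
E(1,2,\ldots,n)\ \emb\ C^{2n}(1).
\]
More generally, $E(1,2,\ldots,n-1,nb)\emb P(1,\ldots,1,b)$ for every integer $b\geq1$.
\smallskip
\item Let $a_1\leq\ldots\leq a_n$ and put $\lambda_0=\max\{a_1,a_2/2\}$. Assume that
$a_2\leq 3a_1$ and that $a_k\leq k\lambda_0$ for $k\geq3$, as is the case whenever
$a_n\leq 3a_1$. Then
\[
E(a_1,\ldots,a_n)\emb C^{2n}(\lambda)\quad\Longleftrightarrow\quad\lambda\geq\lambda_0 .
\]
\end{enumerate}
\end{theorem}

The embedding comes from algebraic geometry. The unit cube is the affine chart $\CC^n$
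of $X_n=(\PP^1)^n$, where each factor has area $1$, and the sections of
$\mathcal O(1,\ldots,1)$ are the polynomials of degree at most one in each variable.
Fulger and Lozovanu \cite[Theorem 1.1 and Lemma 5.1]{FL25} show that in generic linear
coordinates $w_1,\ldots,w_n$ there are such sections with initial terms
$w_1,w_2^2,\ldots,w_n^n$, so that the generic infinitesimal Newton--Okounkov body is a
simplex. Witt Nystr\"om \cite{WN15} turns Newton--Okounkov bodies into embeddings of
toric domains in closed manifolds (see also \cite{Kav19}), and these two results
together fill $X_n$ by $E(1,2,\ldots,n)$. We write down explicit sections, which also
work for $b>1$, and arrange the gluing so that the image stays in the polydisk. The
obstruction in (2) uses spheres with a local tangency constraint.

In dimension six, $E(1,2,3)$ turns out to be the first of infinitely many extremal
ellipsoids. Put $c_0=3$, $c_{k+1}=6-6/c_k$, and $b_k=6/c_k$. The ellipsoids
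$E(1,b_k,c_k)$ are
\[
E(1,2,3),\quad E(1,\tfrac32,4),\quad E(1,\tfrac43,\tfrac92),\quad
E(1,\tfrac97,\tfrac{14}3),\quad E(1,\tfrac{14}{11},\tfrac{33}7),\quad\ldots
\]
They all have the volume of the unit cube, and they converge to
$E(1,3-\sqrt3,3+\sqrt3)$.

\begin{theorem}\label{thm:six}
Let $0<a\leq b\leq c$ satisfy
\begin{equation}\label{eq:range}
\frac1a+\frac1b+\frac1c\ <\ 2 .
\end{equation}
Then the following are equivalent.
\begin{enumerate}
\item $E(a,b,c)\emb E(1,2,3)$.
\item $E(a,b,c)\emb C^6(1)$.
\item $E(a,b,c)\emb X_3=S^2\times S^2\times S^2$.
\item $a\leq1$, and $b\leq b_k$, $c\leq c_k$ for some $k\geq0$.
\end{enumerate}
Each $E(1,b_k,c_k)$ satisfies \eqref{eq:range}. In particular, if
$b_{k+1}<b\leq b_k$, then $E(1,b,c)\emb C^6(1)$ if and only if $c\leq c_k$, without
assuming \eqref{eq:range}.
\end{theorem}

In dimension four, the volume filling ellipsoids with $1/a+1/b<2$ are those with
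$b/a<3+2\sqrt2$, which is exactly the range of the Frenkel--M\"uller staircase. Thus
Theorem \ref{thm:six} is its six-dimensional counterpart. We know of no earlier
infinite staircase for a bounded polydisk of dimension greater than four. The steps are
not those of the four-dimensional cube. They are the ones found by Cristofaro-Gardiner
and Kleinman \cite{CK13} for the target $E(2,3)$, and the embeddings follow from their
theorem and Theorem \ref{thm:main}.

Most of the work lies in the obstruction. Under \eqref{eq:range}, an ellipsoid in $X_3$
contains a monotone Lagrangian torus. The ellipsoid limits the monomials that can occur
in the disk potential of this torus, while a theorem of Tonkonog \cite{Ton18}
prescribes the constant terms of all powers of the potential. Using a rank two cluster
recurrence, we show that the two conditions are incompatible outside the staircase.

Section 2 collects the facts that we quote about ellipsoids and holomorphic curves. The
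embeddings of Theorem \ref{thm:main} are built in Section 3, and Theorem \ref{thm:six}
is proved in Section 4. Section 5 supplies the obstruction that completes Theorem
\ref{thm:main}. Section 6 discusses what remains open.

\section{Background on ellipsoids and holomorphic curves}

\subsection{K\"ahler models and known embeddings of ellipsoids}\label{sec:ellipsoids}
We normalize $dd^c=\frac{i}{2\pi}\partial\bar\partial$. For $a=(a_1,\ldots,a_n)$
consider the exhaustion function
\[
\phi_a(w)\ =\ \log\sum\nolimits_{k=1}^n(1+|w_k|^2)^{a_k}
\]
on $\CC^n$. Its complex Hessian dominates a convex combination, with positive
coefficients, of the Hessians of the $a_k\log(1+|w_k|^2)$. Hence $\phi_a$ is strictly
plurisubharmonic (psh). We use the following facts.

\begin{enumerate}
\item[(i)] $(\CC^n,dd^c\phi_a)$ is symplectomorphic to $E(a)$, equivariantly for the
torus actions. Indeed, put $r_k=|w_k|^2$ and
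$z_k=w_k(\frac1\pi\partial\phi_a/\partial r_k)^{1/2}$. In polar coordinates one sees
that $w\mapsto z$ is symplectic. Moreover
\[
\sum\nolimits_k\frac{\pi|z_k|^2}{a_k}\ =\ 1-\frac{\sum_k(1+r_k)^{a_k-1}}{\sum_k(1+r_k)^{a_k}}
\]
is less than $1$ and tends to $1$ at infinity. So the map is a proper local
diffeomorphism to $E(a)$, hence a diffeomorphism. Taking products of the case $n=1$, the
potential $\sum_i b_i\log(1+|x_i|^2)$ gives a model of $P(b_1,\ldots,b_n)$.
\smallskip

\item[(ii)] There is a smooth regularized maximum $\rmax(s,t)$ that equals $\max(s,t)$
when $|s-t|\geq1$, and takes pairs of smooth (strictly) psh functions to smooth
(strictly) psh functions (\cite[Lemma I.5.18]{Dem12}).
\smallskip

\item[(iii)] If $E(b,c)\emb E(b',c')$, then $E(a,b,c)\emb E(a,b',c')$ for all $a>0$
(\cite[Section 2]{BH11}).
\smallskip

\item[(iv)] Let $r_0=r_1=1$, $r_{2j}=3r_{2j-1}-r_{2j-2}$ and
$r_{2j+1}=2r_{2j}-r_{2j-1}$. Put $\sigma_k=\frac32(r_{k+1}/r_k)^2$ for $k$ even and
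$\sigma_k=\frac23(r_{k+1}/r_k)^2$ for $k$ odd. If $c/b=\sigma_k$ and $bc=6$, then
$E(b,c)\emb E(2,3)$ (\cite[Theorem 1.4]{CK13}).
\end{enumerate}

\subsection{Disk potentials and local tangency invariants}\label{sec:curves}
The manifold $(X_n,\omega)$ is monotone, with $c_1=2[\omega]$. A Lagrangian torus
$T\subset X_n$ is \emph{monotone} if area and Maslov index are positively proportional
on $H_2(X_n,T)$. For a class $B$ of Maslov index $2$, let $n_B$ be the signed number of
$J$-holomorphic disks in class $B$ with boundary through a general point of $T$. The
\emph{potential} of $T$ is the Laurent polynomial $W_T=\sum_Bn_B\,x^{\partial B}$. We
write $\ct$ for the constant term of a Laurent polynomial.

\begin{enumerate}
\item[(v)] The number $n_B$ can be computed with any compatible almost complex
structure for which the disks in class $B$ are regular. These disks have the least
possible area, so they do not bubble. Thus if $n_B\neq0$, then $B$ contains a
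$J$-holomorphic disk for every compatible $J$. See \cite{Aur07} or
\cite[Section 1.1]{Ton18}.
\smallskip

\item[(vi)] The holomorphic disks in $\CC^n$ with boundary on a product of circles are
given by Blaschke products, and are regular. The product of the equators in $X_n$ is
monotone, with potential $\sum_i(t_i+t_i^{-1})$. See \cite{CO06}.
\smallskip

\item[(vii)] For each $N\geq2$, the number $\ct(W_T^N)$ is the same for all monotone
Lagrangian tori $T$ in a given closed monotone symplectic manifold
(\cite[Theorem 1.1 and Corollary 1.2]{Ton18}).
\smallskip

\item[(viii)] Fix a point $o\in X_n$, a compatible complex structure on a small
neighborhood of $o$, and a germ $Y$ of smooth complex hypersurface through $o$. Let
$A\in H_2(X_n)$ have $c_1(A)\geq2$. For a generic compatible extension $J$ of the
complex structure, there are finitely many $J$-holomorphic spheres in class $A$ with a
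marked point that maps to $o$ and at which the intersection order with $Y$ is at least
$c_1(A)-1$. Their signed count $\tau(A)$ is independent of all choices. See
\cite{CM18}, \cite[Section 2.2]{MSi21} and \cite[Section 2.1]{Ton18}.
\end{enumerate}

By (vi) and (vii), every monotone torus $T\subset X_3$ satisfies
\begin{equation}\label{eq:periods}
\ct(W_T^{2N})=\binom{2N}{N}\,\pi_N,\qquad\text{where}\quad
\pi_N=\ct\bigl((t_1+t_2+t_3)^N(t_1^{-1}+t_2^{-1}+t_3^{-1})^N\bigr).
\end{equation}

\section{Embeddings via initial terms and Hankel determinants}

In this section we establish part (1) of Theorem \ref{thm:main}. We first give a
criterion that produces an ellipsoid in a polydisk from polynomials whose initial terms
are pure powers, and then we exhibit the polynomials. The criterion is a variant of the
maximum construction in \cite{WN15}, with a second gluing that leaves the form unchanged
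near infinity.

Given coordinates $w_1,\ldots,w_n$ with positive real weights, the \emph{initial term}
of a polynomial is the sum of its terms of least weight.

\begin{proposition}\label{prop:criterion}
Let $s_1,\ldots,s_n\in\CC[x_1,\ldots,x_n]$ have degree at most $d_i$ in $x_i$ for each
$i$, where $d_i\geq1$. Let $(w_1,\ldots,w_n)$ be a polynomial automorphism of $\CC^n$
fixing the origin, and give $w_k$ a weight $\gamma_k>0$. Suppose that the initial term
of each $s_k$ is a nonzero multiple of $w_k^{a_k}$, with $a_k\geq1$. Then
\[
E(a_1,\ldots,a_n)\ \emb\ P(d_1,\ldots,d_n).
\]
\end{proposition}

\begin{proof}
Scale $s_k$ so that its initial term is $w_k^{a_k}$. Fix $0<\mu<\nu<1$ and
$0<\kappa<1-\nu$. For $t>0$ let $\Phi_t$ be the automorphism
$w_k\mapsto t^{\gamma_k}w_k$, and put
\[
\rho=\sum\nolimits_id_i\log(1+|x_i|^2),\qquad
\Psi_t=\nu\log\Bigl(1+\sum\nolimits_k|t^{-a_k\gamma_k}s_k|^2\Bigr)+\kappa\rho .
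\]
The function $\Psi_t$ is smooth and strictly psh. By the degree bounds,
$\Psi_t-(\nu+\kappa)\rho$ is bounded above for each $t$. As $t\to0$,
\[
\Psi_t\circ\Phi_t\ \longrightarrow\ \nu\psi,\qquad\text{where}\quad
\psi=\log\Bigl(1+\sum\nolimits_k|w_k|^{2a_k}\Bigr),
\]
uniformly on compact sets. Note that $\psi-\phi_a$ is bounded.

Let $U\subset\CC^n$ be a bounded open set. Choose $R$ with $\mu\phi_a+R>\nu\psi+2$ on
$\overline U$. Since $\mu<\nu$, there is a ball $B\supset\overline U$ with
$\mu\phi_a+R<\nu\psi-2$ on $\partial B$. Now fix $t$ so small that
$|\Psi_t\circ\Phi_t-\nu\psi|<1$ on $\overline B$. Define
\[
\Xi=\rmax\bigl(\Psi_t,\ \mu\phi_a\circ\Phi_t^{-1}+R\bigr)\ \text{ on }\Phi_t(B),
\qquad \Xi=\Psi_t\ \text{ elsewhere}.
\]
The two definitions agree near $\Phi_t(\partial B)$. So $\Xi$ is smooth and strictly
psh, and it equals $\mu\phi_a\circ\Phi_t^{-1}+R$ on $\Phi_t(U)$.

For large $R'$, the function $\Xi'=\rmax(\Xi,\rho-R')$ agrees with $\Xi$ on
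$\Phi_t(U)$. Because $\nu+\kappa<1$, it agrees with $\rho-R'$ outside a compact set.
The K\"ahler forms $dd^c\Xi'$ and $dd^c\rho$ therefore differ by the differential of a
compactly supported $1$-form. Moser's argument, applied to the segment between them,
shows that they are symplectomorphic. By (i), $(U,\mu\,dd^c\phi_a)$ embeds in
$P(d_1,\ldots,d_n)$. Since $(\CC^n,\mu\,dd^c\phi_a)\simeq E(\mu a)$, and $U$ and
$\mu<1$ are arbitrary, the claim follows.
\end{proof}

For $b=1$, the next lemma is an explicit form of \cite[Lemma 5.1]{FL25}.

\begin{lemma}\label{lem:hankel}
The hypotheses of Proposition \ref{prop:criterion} can be met with
\[
(d_1,\ldots,d_n)=(1,\ldots,1,b),\qquad (a_1,\ldots,a_n)=(1,2,\ldots,n-1,nb).
\]
\end{lemma}

\begin{proof}
Put $\xi_i=x_i$ for $i<n$ and $\xi_n=x_n^b$. For $j\geq0$ let
$\ell_j=\sum_{i=1}^ni^j\xi_i$. The Cauchy--Binet formula gives Heine's identity for the
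Hankel determinants
\[
s_k\ =\ \det(\ell_{i+j})_{0\leq i,j\leq k-1}\ =\
\sum_{|I|=k}\ \prod_{\substack{i<i'\\ i,i'\in I}}(i-i')^2\ \prod_{i\in I}\xi_i ,
\]
where $I$ runs over subsets of $\{1,\ldots,n\}$. Thus the $s_k$ satisfy the degree
bounds.

By Vandermonde's determinant, both $\ell_0,\ldots,\ell_{n-1}$ and
$\ell_0,\ldots,\ell_{n-2},\xi_n$ are bases of the linear forms in $\xi$. Hence
$w_k=\ell_{k-1}$ for $k<n$ and $w_n=x_n$ define a polynomial automorphism. Give $w_k$
the weight $2^{1-k}$ for $k<n$, and give $w_n$ the weight $2^{1-n}/b$. Each $\ell_j$ is
a linear combination of $w_1,\ldots,w_{n-1},w_n^b$. It follows that for every $j\geq0$
all terms of $\ell_j$ have weight at least $2^{-j}$, and that the initial term of
$\ell_{n-1}$ is a nonzero multiple of $w_n^b$.

A permutation $\sigma$ of $\{0,\ldots,k-1\}$ contributes to $s_k$ terms of weight at
least $\sum_i2^{-(i+\sigma(i))}$. The mean of the numbers $i+\sigma(i)$ is $k-1$. By
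strict convexity the sum exceeds $k\cdot2^{1-k}$, unless $i+\sigma(i)=k-1$ for all $i$.
So $s_k$ and $\pm\ell_{k-1}^k$ have the same initial term.
\end{proof}

Proposition \ref{prop:criterion} and Lemma \ref{lem:hankel} prove Theorem
\ref{thm:main}(1). The embeddings are volume filling because both sides have volume $b$.

\section{Dimension six}

We begin with the arithmetic of the staircase. Let $e_k=3$ for $k$ even and $e_k=2$ for
$k$ odd. Define
\[
q_0=q_1=1,\qquad q_{k+1}=e_kq_k-q_{k-1},\qquad p_k=q_{k+2},\qquad
D_k=p_k+q_k,\qquad\theta_k=\frac{p_k}{D_k}.
\]
The pairs $(p_k,q_k)$ are $(1,1),(2,1),(3,1),(7,2),(11,3),\ldots$ The sequence $q_k$ is
nondecreasing, so $D_k\geq2q_k\geq2$. The $p_k$ satisfy the same recurrence as the
$q_k$, and $D_k=e_{k+1}q_{k+1}$. From this we get
\begin{equation}\label{eq:arith}
p_{k+1}q_k-p_kq_{k+1}=1,\qquad
\theta_{k+1}-\theta_k=\frac1{D_kD_{k+1}},\qquad
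6\,\theta_k(1-\theta_{k+1})=1 .
\end{equation}
Thus $\theta_k$ increases from $\theta_0=\frac12$ to the root
$\theta_\infty=(3+\sqrt3)/6$ of $6\theta(1-\theta)=1$. The last identity shows that
$c_k=6\theta_k$, and therefore
\begin{equation}\label{eq:corners}
1/b_k=\theta_k,\qquad 1/c_k=1-\theta_{k+1}.
\end{equation}
Finally, the number $r_k$ in (iv) is $q_{k+1}$, so $\sigma_k=6\theta_k^2=c_k/b_k$.

Our first lemma describes the potential of a torus that sits inside an ellipsoid. The
principle that positivity of area bounds the Newton polytope of a potential appears in
\cite{STV18}. We give a direct argument for our case.

\begin{lemma}\label{lem:potential}
Suppose that $E=E(a_1,a_2,a_3)$ is symplectically embedded in $X_3$, and that
$\sum_i1/a_i<2$. Then $T=\{\pi|z_1|^2=\pi|z_2|^2=\pi|z_3|^2=\frac12\}\subset E$ is a
monotone torus in $X_3$. After changing the signs of some variables, $W_T$ is the sum of
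$x_1+x_2+x_3$ and a linear combination of monomials $x^v$, for each of which there is an
integer $d\geq1$ with
\[
v_1+v_2+v_3=1-2d\qquad\text{and}\qquad -v_i\leq d/a_i\quad(i=1,2,3).
\]
\end{lemma}

\begin{proof}
The hypothesis says that $T\subset E$. As $E$ is contractible,
$H_2(X_3,T)=H_2(X_3)\oplus\ZZ^3$, where the basis of $\ZZ^3$ is given by the three
coordinate disks. For a class $B=(A,v)$ put $d=\omega(A)\in\ZZ$. Then $B$ has area
$d+\frac12\sum v_i$ and Maslov index $4d+2\sum v_i$. So $T$ is monotone, and the
classes of index $2$ are those with $\sum v_i=1-2d$.

Identify $E$ with $(\CC^3,dd^c\phi_a)$ by (i), so that $T$ is a product of circles.
Let $m\in\RR^3_{\geq0}$ satisfy $\sum m_i/a_i<1$, and put
$h_m=\sum m_i\log|w_i|^2$. Since $h_m\leq(\sum m_i/a_i)\phi_a$, the difference
$\phi_a-h_m$ tends to $+\infty$ at infinity. Choose $R$ with $h_m+R>\phi_a+1$ on $T$.
The function $\rmax(\phi_a,h_m+R)$ equals $\phi_a$ near the poles of $h_m$, so it is
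smooth and psh. It equals $h_m+R$ near $T$, and it equals $\phi_a$ outside a compact set
$K$. Its $dd^c$ therefore extends by $\omega$ to a closed form $\omega_m$ on $X_3$. This
form is cohomologous to $\omega$ and vanishes near $T$. By Stokes' theorem its integral
over the $i$-th coordinate disk is $m_i$. Hence
\[
\int_B\omega_m\ =\ d+\sum\nolimits_im_iv_i .
\]

Let $J$ be an $\omega$-compatible almost complex structure that is the complex structure
of $\CC^3$ near $K$. Then $\omega_m$ is nonnegative on $J$-complex lines. By (v),
$n_B\neq0$ implies $d+\sum m_iv_i\geq0$. Taking $m=0$, and then letting $m$ tend to the
other vertices of the simplex, we obtain $d\geq0$ and $d+a_iv_i\geq0$.

It remains to compute the terms with $d=0$. For these $v\geq0$ and $\sum v_i=1$, so $v$
is a basis vector. Take $m=0$, $K=\{\phi_a\leq R+1\}$, and $J$ as above. A
$J$-holomorphic disk $u$ with $d=0$ has $\int u^*\omega_0=0$, while $\omega_0=\omega$
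outside $K$. So $u$ is locally constant on $u^{-1}(X_3\setminus K)$. Its boundary lies
in $K$, and hence the whole disk lies in $K$. Thus $A=0$, and by (vi) the disks in class
$(0,v)$ are the coordinate disks, with $n_B=\pm1$.
\end{proof}

Next we construct Laurent polynomials in two variables $y,z$ against which $W_T$ will be
compared. They are obtained from one another by mutations, in the sense of
\cite{ACGK12,CMG13}. The \emph{level} of a monomial $y^{-i}z^{-j}$ is $d=i+j+1$. For
instance $y$ and $z$ have level $0$.

\begin{lemma}\label{lem:mutation}
For each $k\geq0$ there is $V_k\in\QQ[y^{\pm1},z^{\pm1}]$ with the following properties.
\begin{enumerate}
\item[(a)] $\ct(V_k^N)=\pi_N$ for all $N\geq1$.
\item[(b)] Every monomial $y^{-i}z^{-j}$ of $V_k$ has level $d\geq0$ and satisfies
$i\leq d\theta_k$ and $d\theta_{k+1}\leq i+1$. The part of level $0$ is $y+z$.
\item[(c)] The monomial $y^{-p_k}z^{1-q_k}$, which has level $D_k$, occurs with
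coefficient $e_kp_k\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $f_k\in\QQ(f_0,f_1)$ for all $k\in\ZZ$ by $f_{k-1}f_{k+1}=(1+f_k)^{e_k}$. We
claim that every $f_l$ is a Laurent polynomial in any two consecutive terms
$f_k,f_{k+1}$. For the rank two cluster recurrence
$g_{k-1}g_{k+1}=1+g_k^{e_{k+1}}$ this is the Laurent phenomenon
\cite[Theorem 3.1]{FZ02}. We may take $f_k=g_k^{e_{k+1}}$. Then $f_l$ is a rational
function of $f_k,f_{k+1}$ and a Laurent polynomial in their roots $g_k,g_{k+1}$, which
gives the claim.

Consider
\[
\mathcal V\ =\ 3+\frac{(1+f_0)^3+2f_1+f_1^2}{f_0f_1}\ =\
3+f_{-1}f_2-(f_0^2+3f_0+3)(f_1+2).
\]
The second expression shows that $\mathcal V$ is a Laurent polynomial in
$f_k,f_{k+1}$ for every $k$. By \eqref{eq:arith}, the equations
\[
f_k=y_k^{p_k}z_k^{q_k},\qquad f_{k+1}=y_k^{p_{k+1}}z_k^{q_{k+1}}
\]
define an invertible monomial change of variables. Define $V_k$ by
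$\mathcal V=V_k(y_k,z_k)$. We verify (a)--(c) by induction.

For $k=0$ we have $f_0=yz$ and $f_1=y^2z$, so
\[
V_0=y+z+3+\frac3y+\frac2{yz}+\frac3{y^2z}+\frac1{y^3z^2}.
\]
As $\theta_0=\frac12$ and $\theta_1=\frac23$, properties (b) and (c) hold by
inspection. For (a), substitute successively $f_1=(1+f_0)g$, then $f_0=(1+g)s$, then
$g=(1+s)t$. This gives
\[
\mathcal V-3\ =\ \frac{(1+g)^2}{f_0g}+\frac{2+f_0}{g}+g
\ =\ s+\frac1s+g+\frac{(1+s)^2}{sg}
\ =\ s+\frac1s+t+\frac1t+st+\frac1{st}.
\]
Each substitution multiplies one variable by a function of the other. It does not change
the part of $\mathcal V^N$ of degree zero in the first variable, so it preserves
constant terms. With $s=t_1/t_2$ and $t=t_2/t_3$ we find
$\mathcal V=(t_1+t_2+t_3)(t_1^{-1}+t_2^{-1}+t_3^{-1})$, and (a) follows.

Now let $k\geq1$, and write $p,q,e$ for $p_k,q_k,e_k$. We have
\begin{equation}\label{eq:change}
y_k=y_{k-1}(1+f_k^{-1})^{eq},\qquad z_k=z_{k-1}(1+f_k^{-1})^{-ep}.
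\end{equation}
Indeed, the right-hand sides satisfy the two equations defining $y_k,z_k$. The first is
clear, and by \eqref{eq:arith} the second reads
$f_{k+1}=f_k^ef_{k-1}^{-1}(1+f_k^{-1})^e$.

For $l\geq0$ let $\wt_l$ be the grading with $\wt_l(y)=q_l$ and $\wt_l(z)=-p_l$. A
monomial $M=y^{-i}z^{-j}$ of level $d$ has $\wt_l(M)=p_l(d-1)-D_li$. Hence
\begin{equation}\label{eq:weights}
i\leq d\theta_l\iff\wt_l(M)\geq-p_l,\qquad\qquad
d\theta_l\leq i+1\iff\wt_l(M)\leq q_l .
\end{equation}
Put $u=y^{-p}z^{-q}$. Multiplication by $u$ raises the level by $D_k$, and
\[
\wt_k(u)=0,\qquad\wt_{k+1}(u)=1,\qquad\wt_{k+1}=e\wt_k-\wt_{k-1}.
\]
Let $F_w$ and $G_w$ be the parts of $V_{k-1}$ and $V_k$ on which $\wt_k=w$. By
\eqref{eq:change}, $V_k=\sum_w(1+u)^{-ew}F_w$. Clearing denominators and comparing
weights yields
\[
G_w=(1+u)^{-ew}F_w .
\]
The same relation holds between the graded parts of $V_{k-1}^N$ and $V_k^N$. Its case
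$w=0$ proves (a).

If $F_w\neq0$, write $F_w=M\cdot Q(u)$, with $M$ a monomial and $Q$ a polynomial of
degree $\delta$ such that $Q(0)\neq0$. Since $G_w$ is a Laurent polynomial,
$G_w=M\cdot\widetilde Q(u)$ for a polynomial $\widetilde Q$ of degree $\delta-ew$ with
$\widetilde Q(0)=Q(0)$. So the levels remain nonnegative and the part of level $0$ is
unchanged. The monomials of $V_{k-1}$ satisfy $i\leq d\theta_{k-1}\leq d\theta_k$. By
\eqref{eq:weights}, only weights $w\geq-p$ occur, and this is the first inequality in
(b). The largest value of $\wt_{k+1}$ on the monomials of $G_w$ is
\[
\wt_{k+1}(Mu^\delta)-ew\ =\ -\wt_{k-1}(Mu^\delta)\ \leq\ p_{k-1}\ =\ q_{k+1},
\]
because $Mu^\delta$ occurs in $V_{k-1}$. By \eqref{eq:weights} this is the second
inequality in (b).

Finally, a monomial of $F_{-p}$ has $d\theta_k=i\leq d\theta_{k-1}$, which forces
$d=0$. Thus $F_{-p}=z$ and $G_{-p}=z(1+u)^{ep}$. The coefficient of $zu$ is $ep$,
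proving (c).
\end{proof}

Comparing the two lemmas gives one obstruction for each step of the staircase.

\begin{proposition}\label{prop:corner}
Suppose that $E(1/\alpha,1/\beta,1/\gamma)\emb X_3$, where
$\alpha\geq\beta\geq\gamma>0$ and $\alpha+\beta+\gamma<2$. Then $\alpha\geq1$. If
moreover $\beta<\theta_k$ and $\gamma<1-\theta_k$ for some $k\geq0$, then
\[
\alpha\ \geq\ 1+\frac1{D_k}.
\]
\end{proposition}

\begin{proof}
A counterexample to either statement remains one after multiplying
$(\alpha,\beta,\gamma)$ by a number slightly larger than $1$. So we may assume that the
whole ellipsoid is embedded. Let $W(x,y,z)$ be the potential from Lemma
\ref{lem:potential}. Changing signs of variables does not affect constant terms, so $W$
satisfies \eqref{eq:periods}. Each monomial of $W$ has total degree $1-2d$ with
$d\geq0$. In a product of $2N$ monomials that contributes to $\ct(W^{2N})$, the values
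of $d$ therefore add up to $N$.

Since $\ct(W^2)=6$, some monomial has $d=1$. One of its exponents is negative, and Lemma
\ref{lem:potential} gives $\alpha\geq1$.

Write $\theta=\theta_k$ and $D=D_k$. Assume that $\beta<\theta$, $\gamma<1-\theta$ and
$\alpha<1+1/D$. Let $x^{-h}y^{-i}z^{-j}$ be a monomial of $W$ with $1\leq d\leq D$. Then
\[
h+i+j=2d-1,\qquad h\leq d\alpha<d+1,\qquad i<d\theta,\qquad j<d(1-\theta).
\]
So $h\leq d$ and $i+j\leq d-1$, and both must be equalities. It follows that
$i<d\theta<i+1$. In particular $d\neq D$, because $D\theta$ is an integer. For $d\geq1$
let
\[
M_d=y^{-\lfloor d\theta\rfloor}z^{-(d-1-\lfloor d\theta\rfloor)},
\]
a monomial of level $d$. We have shown that, up to terms with $d>D$,
\[
W=x+y+z+\sum_{d=1}^{D}\eta_d\,x^{-d}M_d,\qquad\text{with }\eta_D=0 .
\]

Put $U=y+z+\sum_{d=1}^D\eta_dM_d$, and let $1\leq N\leq D$. In a product contributing to
$\ct(W^{2N})$, the factors other than $x$ have total $x$-exponent $-N$. So exactly $N$
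factors are equal to $x$. Conversely, in a product contributing to $\ct(U^N)$ the levels
add up to $N$. Hence $\ct(W^{2N})=\binom{2N}N\ct(U^N)$, and \eqref{eq:periods} gives
\[
\ct(U^N)=\pi_N=\ct(V_k^N)\qquad(1\leq N\leq D).
\]

By Lemma \ref{lem:mutation}(b), a monomial of $V_k$ of level $d\geq1$ has
$i\leq d\theta<i+1$. Thus $V_k=y+z+\sum_{d\geq1}\eta'_dM_d$, and $\eta'_D\neq0$ by Lemma
\ref{lem:mutation}(c). Let $N\leq D$ be the least index with $\eta_N\neq\eta_N'$, and
write $M_N=y^{-i}z^{-j}$. Here $i,j\geq0$ and $i+j=N-1$. In the constant term of an
$N$-th power, levels greater than $N$ do not appear, and $M_N$ appears only together
with $i$ factors $y$ and $j$ factors $z$. Therefore
\[
\ct(V_k^N)-\ct(U^N)=\frac{N!}{i!\,j!}\,(\eta_N'-\eta_N)\neq0,
\]
a contradiction.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:six}}]
Since $c_k/b_k=\sigma_k$ and $b_kc_k=6$, facts (iv) and (iii) give
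$E(1,b_k,c_k)\emb E(1,2,3)$. So (4) implies (1). Theorem \ref{thm:main}(1) shows that
(1) implies (2), and (2) implies (3) because $C^6(1)\subset X_3$. None of these steps
uses \eqref{eq:range}.

Assume (3), and put $(\alpha,\beta,\gamma)=(1/a,1/b,1/c)$. Proposition
\ref{prop:corner} gives $\alpha\geq1$. Let
\[
\Gamma(s,t)=6st(2-s-t).
\]
This function decreases in $s$ when $s\geq1$ and $t>0$, and it decreases in $t$ when
$s\geq1$ and $t\geq\frac12$. The volume bound is $6\alpha\beta\gamma\geq1$. Together
with \eqref{eq:range} it gives
\begin{equation}\label{eq:volume}
\Gamma(\alpha,\beta)>1 .
\end{equation}
As $\Gamma(1,\theta_\infty)=1$, we conclude that $\beta<\theta_\infty$. Let $k\geq0$ be
the least index with $\beta<\theta_k$.

We claim that $\gamma\geq1-\theta_k$. Otherwise $\alpha\geq1+1/D_k$ by Proposition
\ref{prop:corner}. If $k=0$, then
\[
\Gamma(\alpha,\beta)\leq\Gamma(\tfrac32,\beta)=9\beta(\tfrac12-\beta)\leq\tfrac9{16}.
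\]
If $k\geq1$, then $\beta\geq\theta_{k-1}\geq\frac12$. By \eqref{eq:arith} we have
$6\theta_{k-1}=D_k/q_k$ and $1-\theta_{k-1}\leq(q_k+\frac12)/D_k$. Using
$D_k\geq2q_k$, we get
\[
\Gamma(\alpha,\beta)\ \leq\ \Gamma\Bigl(1+\frac1{D_k},\theta_{k-1}\Bigr)\ \leq\
\Bigl(1+\frac1{D_k}\Bigr)\Bigl(1-\frac1{2q_k}\Bigr)\ <\ 1 .
\]
Both cases contradict \eqref{eq:volume}, and the claim follows. Since
$1-\theta_k\leq\gamma\leq\beta<\theta_k$, we have $k\geq1$. Now $\beta\geq\theta_{k-1}$
and $\gamma\geq1-\theta_k$ mean $b\leq b_{k-1}$ and $c\leq c_{k-1}$, by
\eqref{eq:corners}. This is (4).

For the last assertions, \eqref{eq:corners} gives $1/b_k+1/c_k<1$ and
$1/b_{k+1}+1/c_k=1$. Let $b_{k+1}<b\leq b_k$. If $c\leq c_k$, then $E(1,b,c)$ lies in
$E(1,b_k,c_k)$ and so embeds. If $c>c_k$, then $E(1,b,c)$ satisfies \eqref{eq:range} and
violates (4).
\end{proof}

\begin{remark}
The first three obstructions can be checked by hand from $\pi_1,\ldots,\pi_4=3,15,93,639$.
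For $k=0,1,2$ the equations $\ct(U^N)=\pi_N$ with $N<D_k$ force $U$ to be
\[
y+z+3,\qquad y+z+3+\frac3y,\qquad y+z+3+\frac3y+\frac4{y^2}.
\]
The corresponding values of $\ct(U^{D_k})$ are $9$, $81$ and $603$, instead of $15$,
$93$ and $639$.
\end{remark}

\section{Sharp embeddings in arbitrary dimension}

We now finish the proof of Theorem \ref{thm:main}. The ellipsoids in part (2) need not
contain a monotone torus of the kind used above, so we work with closed curves. Local
tangency constraints were used to obstruct stabilized embeddings in \cite{Sie19,CHS22}.
Here a single such count suffices.

\begin{lemma}\label{lem:tangency}
Let $n\geq2$ and $a_1\leq\ldots\leq a_n$. If $E(a_1,\ldots,a_n)\emb X_n$, then
\[
\min\{3a_1,a_2\}\leq2 .
\]
\end{lemma}

\begin{proof}
Let $A$ be the sum of the classes of the first two factors. Then $\omega(A)=2$ and
$c_1(A)=4$. We first check that the invariant $\tau(A)$ of (viii) is nonzero.

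Take the product complex structure $J_0$, the origin $o$, and
$Y=\{x_2=x_1+x_1^3\}$. All $J_0$-spheres are regular. Those in class $A$ with a marked
point at $o$ are
\[
\zeta\ \longmapsto\ \Bigl(\zeta,\frac{r\zeta}{1+s\zeta},0,\ldots,0\Bigr),
\qquad r\in\CC^*,\ s\in\CC .
\]
Intersection order at least $3$ with $Y$ means $r-1=rs=0$. These equations have one
solution, and it is transverse. It persists, and is locally unique, for $J$ close to
$J_0$ and equal to $J_0$ near $o$. If there were other solutions for a sequence of such
$J$ tending to $J_0$, they would subconverge to a union of two lines parallel to the
first two axes. Such a union has local intersection number at most $2$ with $Y$ at $o$,
whereas continuity of intersection numbers requires at least $3$. Hence $\tau(A)=\pm1$.

After decreasing the $a_k$ slightly, we may assume that they are rational, with common
denominator $N$, and that $(\CC^n,dd^c\phi_a)$ is embedded in $X_n$. Now let $o$ be the
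image of the origin, and let $Y=\{w_1=0\}$. The function
\[
\chi=\frac1N\log\sum\nolimits_k|w_k|^{2Na_k}
\]
is smooth and psh away from the origin, and $\chi\leq\phi_a$. Fix $\mu,\kappa>0$ with
$\mu+\kappa<1$. Choose $R$ so that $\chi'=\mu\chi+\kappa\phi_a+R$ exceeds $\phi_a+1$ on
the unit sphere. Let $\widetilde\phi$ be $\chi'$ on the unit ball and
$\rmax(\chi',\phi_a)$ outside it. Then $\widetilde\phi$ is smooth and strictly psh on
$\CC^n\setminus\{0\}$, and it equals $\phi_a$ outside a compact set $K$. So
\[
\widetilde\omega=\omega+dd^c(\widetilde\phi-\phi_a)
\]
is a symplectic form on $X_n\setminus\{o\}$. It tames any $\omega$-compatible $J$ that
is the complex structure of $\CC^n$ near $K$. Perturb such a $J$ slightly, outside a
small neighborhood of $o$, to make it generic. It is still tamed by $\widetilde\omega$.

Since $\tau(A)\neq0$, there is a $J$-holomorphic sphere $u$ in class $A$ and a point
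$\zeta_0\in u^{-1}(o)$ at which $w_1\circ u$ vanishes to order at least $3$. Near each of
the finitely many points $\zeta\in u^{-1}(o)$, in a local coordinate $t$, the function
$(\widetilde\phi-\phi_a)\circ u$ is the sum of a smooth function and
$\mu\,\nu_\zeta\log|t|^2$, where
\[
\nu_\zeta=\min\nolimits_k\ a_k\ord_\zeta(w_k\circ u)\ >\ 0 .
\]
The Poincar\'e--Lelong formula gives
\[
0\ \leq\ \int_{\PP^1\setminus u^{-1}(o)}u^*\widetilde\omega\ =\
2-\mu\sum\nolimits_\zeta\nu_\zeta .
\]
As $\nu_{\zeta_0}\geq\min\{3a_1,a_2\}$, letting $\mu\to1$ proves the lemma.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
Part (1) was proved in Section 3. In part (2) we have $a_k\leq k\lambda_0$ for all
$k\geq1$. Hence
\[
E(a_1,\ldots,a_n)\ \subseteq\ E(\lambda_0,2\lambda_0,\ldots,n\lambda_0)\ \emb\
C^{2n}(\lambda_0).
\]
Conversely, suppose that $E(a_1,\ldots,a_n)\emb C^{2n}(\lambda)$. Nonsqueezing gives
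$a_1\leq\lambda$. After rescaling, Lemma \ref{lem:tangency} gives
$a_2=\min\{3a_1,a_2\}\leq2\lambda$. So $\lambda\geq\lambda_0$.
\end{proof}

\section{Remaining questions}

\begin{problem}
Decide whether conditions (1) and (2) of Theorem \ref{thm:six} are equivalent for all
ellipsoids.
\end{problem}

In dimension four, $C^4(1)$ and $E(1,2)$ admit the same ellipsoids by \cite{FM15}. Our
results leave the six-dimensional question open even for $E(1,b,c)$ with
$1<b<3-\sqrt3$. There the volume filling ellipsoids violate \eqref{eq:range}, and the
torus of Lemma \ref{lem:potential} no longer fits inside them.

\begin{problem}
Does $C^{2n}(1)$ have an infinite staircase when $n\geq4$?
\end{problem}

The method of Section 4 cannot detect one. If $\sum1/a_k<2$ and $a_1\leq1$, then
$a_1\cdots a_n>(n-1)^{n-1}$, and this exceeds $n!$ for $n\geq4$. So in these dimensions
volume and nonsqueezing already exclude every ellipsoid in the range analogous to
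\eqref{eq:range}.

\begin{problem}
Let $d_1,\ldots,d_n$ be positive integers, each dividing the next. Is it true that
\[
E(d_1,2d_2,\ldots,nd_n)\emb P(d_1,\ldots,d_n)\,?
\]
\end{problem}

The two sides have the same volume and the same Gromov width. Theorem \ref{thm:main}
gives a positive answer when $d_1=\ldots=d_{n-1}$, and for $n=2$ this recovers an
embedding from \cite{CFS17}. By Proposition \ref{prop:criterion}, it would be enough to
find a substitute for the Hankel determinants in other multidegrees.

\begin{thebibliography}{CHMP20}

\bibitem[ACGK12]{ACGK12} M. Akhtar, T. Coates, S. Galkin and A. Kasprzyk,
\emph{Minkowski polynomials and mutations}, SIGMA 8 (2012), 094.

\bibitem[Aur07]{Aur07} D. Auroux, \emph{Mirror symmetry and T-duality in the complement
of an anticanonical divisor}, J. G\"okova Geom. Topol. 1 (2007).

\bibitem[BH11]{BH11} O. Buse and R. Hind, \emph{Symplectic embeddings of ellipsoids in
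dimension greater than four}, Geom. Topol. 15 (2011).

\bibitem[BH13]{BH13} O. Buse and R. Hind, \emph{Ellipsoid embeddings and symplectic
packing stability}, Compos. Math. 149 (2013).

\bibitem[CO06]{CO06} C.-H. Cho and Y.-G. Oh, \emph{Floer cohomology and disc instantons
of Lagrangian torus fibers in Fano toric manifolds}, Asian J. Math. 10 (2006).

\bibitem[CM18]{CM18} K. Cieliebak and K. Mohnke, \emph{Punctured holomorphic curves and
Lagrangian embeddings}, Invent. Math. 212 (2018).

\bibitem[CFS17]{CFS17} D. Cristofaro-Gardiner, D. Frenkel and F. Schlenk,
\emph{Symplectic embeddings of four-dimensional ellipsoids into integral polydiscs},
Algebr. Geom. Topol. 17 (2017).

\bibitem[CH18]{CH18} D. Cristofaro-Gardiner and R. Hind, \emph{Symplectic embeddings of
products}, Comment. Math. Helv. 93 (2018).

\bibitem[CHS22]{CHS22} D. Cristofaro-Gardiner, R. Hind and K. Siegel, \emph{Higher
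symplectic capacities and the stabilized embedding problem for integral ellipsoids},
J. Fixed Point Theory Appl. 24 (2022).

\bibitem[CHMP20]{CHMP20} D. Cristofaro-Gardiner, T. Holm, A. Mandini and A. R. Pires,
\emph{On infinite staircases in toric symplectic four-manifolds}, arXiv:2004.13062.

\bibitem[CK13]{CK13} D. Cristofaro-Gardiner and A. Kleinman, \emph{Ehrhart polynomials
and symplectic embeddings of ellipsoids}, arXiv:1307.5493.

\bibitem[CMG13]{CMG13} J. A. Cruz Morales and S. Galkin, \emph{Upper bounds for
mutations of potentials}, SIGMA 9 (2013), 005.

\bibitem[Dem12]{Dem12} J.-P. Demailly, \emph{Complex analytic and differential
geometry}, online book, 2012.

\bibitem[FZ02]{FZ02} S. Fomin and A. Zelevinsky, \emph{Cluster algebras I: Foundations},
J. Amer. Math. Soc. 15 (2002).

\bibitem[FM15]{FM15} D. Frenkel and D. M\"uller, \emph{Symplectic embeddings of 4-dim
ellipsoids into cubes}, J. Symplectic Geom. 13 (2015).

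\bibitem[FL25]{FL25} M. Fulger and V. Lozovanu, \emph{Infinitesimal Newton--Okounkov
bodies on products of curves}, arXiv preprint, 2025.

\bibitem[Gro85]{Gro85} M. Gromov, \emph{Pseudo holomorphic curves in symplectic
manifolds}, Invent. Math. 82 (1985).

\bibitem[Gut08]{Gut08} L. Guth, \emph{Symplectic embeddings of polydisks}, Invent. Math.
172 (2008).

\bibitem[Kav19]{Kav19} K. Kaveh, \emph{Toric degenerations and symplectic geometry of
smooth projective varieties}, J. Lond. Math. Soc. 99 (2019).

\bibitem[MS12]{MS12} D. McDuff and F. Schlenk, \emph{The embedding capacity of
4-dimensional symplectic ellipsoids}, Ann. of Math. 175 (2012).

\bibitem[MSi21]{MSi21} D. McDuff and K. Siegel, \emph{Counting curves with local
tangency constraints}, J. Topol. 14 (2021).

\bibitem[OAI26]{OAI26} OpenAI, \emph{Symplectic ball packings in higher dimensions},
preprint, github.com/openai/math, 2026.

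\bibitem[Sch18]{Sch18} F. Schlenk, \emph{Symplectic embedding problems, old and new},
Bull. Amer. Math. Soc. 55 (2018).

\bibitem[STV18]{STV18} E. Shelukhin, D. Tonkonog and R. Vianna, \emph{Geometry of
symplectic flux and Lagrangian torus fibrations}, arXiv:1804.02044.

\bibitem[Sie19]{Sie19} K. Siegel, \emph{Higher symplectic capacities},
arXiv:1902.01490.

\bibitem[Ton18]{Ton18} D. Tonkonog, \emph{String topology with gravitational
descendants, and periods of Landau--Ginzburg potentials}, arXiv:1801.06921.

\bibitem[Ush18]{Ush18} M. Usher, \emph{Infinite staircases in the symplectic embedding
problem for four-dimensional ellipsoids into polydisks}, arXiv:1801.06762.

\bibitem[WN15]{WN15} D. Witt Nystr\"om, \emph{Okounkov bodies and the K\"ahler geometry
of projective manifolds}, arXiv:1510.00510.

\end{thebibliography}

\end{document}
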